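\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Np}{N_{+}}
\newcommand{\Nm}{N_{-}}
\newcommand{\sq}{\square}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}

\title[Sharper error terms in Gauss's mean value formulas]{Sharper error terms in Gauss's mean value formulas\\ for class numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Gauss's mean value formulas for class numbers of binary quadratic forms hold with error term $O(N^{13/20+\eps})$, for both signs of the discriminant. The previous exponents, due to Jia, Luo, Song and Xiong, were $55/84$ unconditionally and $118/181>13/20$ under the Lindel\"of hypothesis. Our exponent drops to $533/825$ if Dirichlet $L$-functions have no zeros in $\mathrm{Re}\,s>7/8$, and to $119/192$ under the Lindel\"of hypothesis for quadratic characters. In the sphere problem we obtain the exponents $13/10$, $1066/825$ and $119/96$, respectively. The main new tool is a mean square estimate over Farey fractions, in which positivity is used to make the denominators factorable.
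\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Gauss's mean value formulas}
A discriminant is an integer $D\equiv0,1\pmod4$. If $D$ is not a square, $h(D)$ counts the proper equivalence classes of primitive binary quadratic forms of discriminant $D$, taken positive definite if $D<0$. For $D>0$, the unit $\varepsilon_D=(t+u\sqrt D)/2$ comes from the smallest positive solution of $t^2-Du^2=4$. Squares and non-discriminants contribute zero to all sums of class numbers.

The average behaviour of $h(D)$ and of $h(D)\log\varepsilon_D$ was described by Gauss \cite[Articles 302, 304]{Ga}. The leading terms were confirmed by Lipschitz for $D<0$ and by Siegel \cite{Si} for $D>0$, and Shintani \cite{Sh} found the second term for $D>0$. The error term $O(N^{21/32+\eps})$ for sums up to $N$ is due to Chamizo and Iwaniec \cite{CI2} and to Chamizo and Ubis \cite{CU}; it rests on the work of Chamizo and Iwaniec \cite{CI1} and Heath-Brown \cite{HB} on the sphere problem. Using the new estimates of Bellotti and Kerr \cite{BK} for that problem, Jia, Luo, Song and Xiong \cite{JLSX} recently reached the exponent $55/84=0.65476\ldots$. They also obtained $0.65222\ldots$ from the zero-free half-plane $\mathrm{Re}\,s>7/8$, and $118/181=0.65193\ldots$ from the Lindel\"of hypothesis.

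\subsection{Main Results}
Our first two theorems go below all three of these exponents, without any hypothesis.

\begin{theorem}\label{thm:neg}
For every $\eps>0$,
\begin{align*}
\sum_{n\le N}h(-4n)&=\frac{4\pi}{21\,\zeta(3)}\,N^{3/2}-\frac{2}{\pi^2}\,N+O_\eps\big(N^{13/20+\eps}\big),\\
\sum_{n\le N}h(-n)&=\frac{\pi}{18\,\zeta(3)}\,N^{3/2}-\frac{3}{2\pi^2}\,N+O_\eps\big(N^{13/20+\eps}\big).
\end{align*}
\end{theorem}

\begin{theorem}\label{thm:pos}
With $C=\log(2\pi)-\zeta'(2)/\zeta(2)-1$ and $C'=C+\frac83\log 2$, we have for every $\eps>0$
\begin{align*}
\sum_{n\le N}h(n)\log\varepsilon_n&=\frac{\pi^2}{18\,\zeta(3)}\,N^{3/2}-\frac{3}{\pi^2}\,(C+\log N)\,N+O_\eps\big(N^{13/20+\eps}\big),\\
\sum_{n\le N}h(4n)\log\varepsilon_{4n}&=\frac{4\pi^2}{21\,\zeta(3)}\,N^{3/2}-\frac{4}{\pi^2}\,(C'+\log N)\,N+O_\eps\big(N^{13/20+\eps}\big).
\end{align*}
\end{theorem}

Each of the two hypotheses considered in \cite{JLSX} gives a further gain.

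\begin{theorem}\label{thm:zf}
If all Dirichlet $L$-functions are zero-free in $\mathrm{Re}\,s>7/8$, then the exponent $13/20$ in Theorems~\ref{thm:neg} and~\ref{thm:pos} can be replaced by $533/825=0.64606\ldots$.
\end{theorem}

\begin{theorem}\label{thm:lin}
If $L(\frac12+it,\chi)\ll_\eps(k(1+|t|))^\eps$ for all primitive quadratic characters $\chi$ of conductor $k$, then the exponent $13/20$ in Theorems~\ref{thm:neg} and~\ref{thm:pos} can be replaced by $119/192=0.61979\ldots$.
\end{theorem}

A proof of the first hypothesis has been announced in \cite{OAI}, and a proof of the Generalized Riemann Hypothesis, which implies both, in \cite{Al}. We do not use these announcements. The exponent one expects is $1/2$, and even Theorem~\ref{thm:lin} falls well short of it. To reach it by the present method one would need, among other things, square-root cancellation in the sums $\sum_{q\sim Q}e(X/q)$.

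\subsection{Relation with the sphere problem}
A bound for the sphere problem does not imply the theorems above (see \cite[Section 1.3]{JLSX}). In the other direction, our estimates for Hurwitz class numbers give the following.

\begin{corollary}\label{cor:sphere}
For every $\eps>0$,
\[
\#\{\mathbf x\in\Z^3:\|\mathbf x\|\le R\}=\frac{4\pi}3R^3+O_\eps\big(R^{13/10+\eps}\big).
\]
The exponent becomes $1066/825=1.29212\ldots$ under the hypothesis of Theorem~\ref{thm:zf}, and $119/96=1.23958\ldots$ under that of Theorem~\ref{thm:lin}.
\end{corollary}

For comparison, the exponents in \cite{BK} are $55/42=1.30952\ldots$ and, with the zero-free half-plane, $1.30445\ldots$. Under the Generalized Riemann Hypothesis the exponent $5/4$ was known (see \cite{HB} and \cite[Section 1]{BK}).

\subsection{Outline of the proof}
Let $R=\sqrt N$. The error term is $R$ times a sum of double character sums $\cS$, in which the discriminant runs over an interval of length $L$ and the modulus has size $Q\le R^{1+\eps}$. The papers cited above treat small $L$ by character sum estimates and large $L$ by exponential sums over a dual lattice. We choose the method separately for each pair $(L,Q)$.

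Put $H=Q/L$ and $M=R^2/L^2$. Poisson summation bounds $|\cS|^2$ by the mean square of the sums $\sum_{n\asymp L}e(R^2/(n+\theta))$ over the Farey fractions $\theta$ of order $H$. Two applications of Cauchy's inequality, as in \cite{CI1}, produce a diagonal term $M^{1/4}$ in the bound for $\cS$. This is the term that fixes the smoothing width in \cite{BK} and \cite{JLSX}.

We reduce it as follows. After the first application of Cauchy's inequality we are summing a non-negative function over the fractions $a/h$. We may therefore enlarge the sum to all fractions $a/(hp)$, and average over $p\sim P$. The dual frequencies then acquire a factor $p$, which can be kept inside the second application of Cauchy's inequality. The diagonal term becomes $(M/P)^{1/4}$ (Proposition~\ref{prop:main}). This device is in the spirit of Vinogradov's shifts by products and of Iwaniec's averaging over the level \cite{Iw}.

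The remaining pairs $(L,Q)$ are covered by the character sum estimate of Bellotti and Kerr and by the Weyl bound. For Theorem~\ref{thm:lin} only small $H$ matter, and there we use Bourgain's exponent pair and the double large sieve. Section~\ref{sec:prelim} collects the arithmetic identities, Sections~\ref{sec:char} and~\ref{sec:farey} contain the estimates for $\cS$, Section~\ref{sec:boundary} passes to short sums of $L$-values, and Section~\ref{sec:proofs} completes the proofs.

\subsection{Notation}
The parameter $R$ is large, and $A\lesssim B$ means $|A|\ll_\eps R^\eps B$ for every $\eps>0$. We put $e(x)=e^{2\pi ix}$ and $\hat f(\xi)=\int f(x)e(-x\xi)\,dx$, and $n\sim A$ means $A\le n<2A$. The Kronecker symbol of a discriminant $D$ is $\chi_D$, and $(\frac\cdot q)$ is the Jacobi symbol. The letter $q$ always stands for an odd positive integer. In Sections~\ref{sec:char} and~\ref{sec:farey}, where no class numbers occur, $h$ is an integer variable.

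\section{Class numbers and Zagier's \texorpdfstring{$L$}{L}-series}\label{sec:prelim}

\subsection{Class numbers}
As in \cite{CU} and \cite{JLSX}, let $\Nm(n)$ be the Hurwitz class number of discriminant $-n$, and let $\Np(n)=\sum_{d^2\mid n}h(n/d^2)\log\varepsilon_{n/d^2}$. For a discriminant $D\ne0$ put
\[
\cL_D(s)=\sum_{\substack{d^2\mid D\\ D/d^2\equiv0,1\ (4)}}d^{1-2s}L(s,\chi_{D/d^2})=\sum_{m\ge1}\frac{c_D(m)}{m^s}.
\]
For non-square discriminants $\pm n$, Dirichlet's class number formula gives
\begin{equation}\label{eq:cnf}
\Np(n)=\sqrt n\,\cL_n(1),\qquad \Nm(n)=\pi^{-1}\sqrt n\,\cL_{-n}(1).
\end{equation}
The function $\cL_D$ is Zagier's series \cite[Proposition 3]{Za}; see \cite{SY} for its use in short sums. Let $\gamma(s)=\pi^{-s/2}\Gamma(\frac{s+\mathfrak a}2)$, with $\mathfrak a=0$ for $D>0$ and $\mathfrak a=1$ for $D<0$. If $D$ is not a square, then $\Lambda(s)=|D|^{s/2}\gamma(s)\cL_D(s)$ is entire and $\Lambda(s)=\Lambda(1-s)$.

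\begin{lemma}\label{lem:afe}
There is a function $V$, depending only on the sign of $D$, such that
\[
\cL_D(1)=\sum_{m\ge1}\frac{c_D(m)}mV\Big(\frac m{\sqrt{|D|}}\Big)
\]
for non-square $D$. It satisfies $y^jV^{(j)}(y)\ll_{j,A}(1+y)^{-A}$, and for all $t>0$
\begin{equation}\label{eq:Vsq}
\sum_{q=\sq}\frac{V(tq)}q=\frac{\pi^2}8+O(t^{9/10}).
\end{equation}
\end{lemma}

\begin{proof}
By the functional equation, $\Lambda(1)=\frac1{2\pi i}\int_{(2)}(\Lambda(1+u)+\Lambda(u))e^{u^2}\frac{du}u$. This gives the formula, with
\[
V(y)=\frac1{2\pi i}\int_{(2)}\tilde V(u)y^{-u}\,du,\qquad \tilde V(u)=\frac{\gamma(1+u)}{\gamma(1)}\Big(\frac{e^{u^2}}u+\frac{e^{(u+1)^2}}{u+1}\Big).
\]
The only pole of $\tilde V$ in $\mathrm{Re}\,u>-1$ is at $u=0$, with residue $1$, and the bounds for $V$ follow by moving the contour. The sum in \eqref{eq:Vsq} is the integral of $\tilde V(u)t^{-u}(1-2^{-2-2u})\zeta(2+2u)$. Since $\tilde V(-\frac12)=0$, we can move to $\mathrm{Re}\,u=-\frac9{10}$ and cross only the pole at $0$.
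\end{proof}

\subsection{The odd coefficients}
For $n\in\Z$ put
\[
\lambda_q(n)=\sum_{d^2\mid(q,n)}d\,\Big(\frac{n/d^2}{q/d^2}\Big).
\]
Separating the powers of $2$ in the definition of $\cL_D$, we find
\begin{equation}\label{eq:cD}
c_D(2^aq)=\sum_{2i+j=a}2^i\chi_{D/4^i}(2)^j\lambda_q(D/4^i),
\end{equation}
where $i,j\ge0$ and $D/4^i$ is required to be a discriminant. Let $\iota_q=1$ if $q\equiv1\pmod 4$, and $\iota_q=\sqrt{-1}$ otherwise.

\begin{lemma}\label{lem:lambda}
\textup{(a)} We have $|\lambda_q(n)|=d$ if $(q,n)=d^2$, and $\lambda_q(n)=0$ if $(q,n)$ is not a square. In particular $\sum_{q\le Q}|\lambda_q(n)|\ll Q\log2Q$, uniformly in $n$.

\textup{(b)} The function $\lambda_q(n)$ has period $q$ in $n$, and period $8|n|$ in $q$ if $n\neq0$. If $(u,q)=1$, then $\lambda_q(un)=(\frac uq)\lambda_q(n)$.

\textup{(c)} For every $m\in\Z$ we have $\sum_{n\bmod q}\lambda_q(n)e(mn/q)=\iota_q\sqrt q\,\lambda_q(m)$. In particular the mean value of $\lambda_q$ is $\one_{q=\sq}$.
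\end{lemma}

\begin{proof}
Parts (a) and (b) are immediate from the properties of the Jacobi symbol. As $\lambda_q(n)$ is multiplicative in $q$, the Chinese remainder theorem and quadratic reciprocity reduce (c) to a prime power $q=p^k$. The term $d=p^i$ contributes $p^i\sum_{n\bmod p^l}(\frac n{p^l})e(mn/p^l)$, where $l=k-2i$. If $l=2j+1$, this equals $\iota_q\sqrt q\,p^j(\frac{m/p^{2j}}p)$ when $p^{2j}\mid m$, and vanishes otherwise. This proves (c) for odd $k$. For even $k$ the inner sums are Ramanujan sums, and the total is
\[
p^{k/2}\Big(1+\sum_{1\le j\le k/2}\big(p^j\one_{p^{2j}\mid m}-p^{j-1}\one_{p^{2j-1}\mid m}\big)\Big)=\sqrt q\,\lambda_q(m).\qedhere
\]
\end{proof}

\section{Character sums over short intervals}\label{sec:char}

Fix a Schwartz function $W$ such that $\hat W$ is supported in $\frac12\le|\xi|\le2$. Let $w$ be smooth and supported in $[\frac12,2]$, with $w^{(j)}\ll_j1$. For a class $\nu\bmod8$ and real numbers $X,L,Q$ with
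\begin{equation}\label{eq:range}
L\ge1,\qquad1\le Q\le R,\qquad R^{-1/4}Q^2\le|X|\le R^2,
\end{equation}
put
\[
\cS=\frac1Q\sum_qw\Big(\frac qQ\Big)\sum_{n\equiv\nu\ (8)}\lambda_q(n)W\Big(\frac{n-X}L\Big).
\]
We call an exponent $\sigma$ \emph{admissible} if $\cS\lesssim R^\sigma$ for all such sums.

Let $H=Q/L$. Poisson summation modulo $8q$ and Lemma~\ref{lem:lambda} give
\begin{equation}\label{eq:dual}
\cS=\frac1{8H}\sum_q\frac{w(q/Q)}{\sqrt q}\sum_{0<|h|\le32H}\iota_q\Big(\frac2q\Big)e\Big(\frac{h\nu q}8\Big)\lambda_q(h)\,\hat W\Big(\frac{hL}{8q}\Big)e\Big(-\frac{hX}{8q}\Big).
\end{equation}
Thus $\cS=0$ unless $L\le32Q$, which we assume from now on. The next lemma is the analogue of \cite[Proposition 3.2]{BK} for the coefficients $\lambda_q$.

\begin{lemma}\label{lem:BK}
We have $\cS\lesssim(QL)^{1/4}+Q^{1/2}L^{-1/4}$. In particular $\cS\lesssim Q^{1/2}$.
\end{lemma}

\begin{proof}
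Writing $\hat W$ as a Fourier integral, we see from \eqref{eq:dual} that
\[
\cS\ll\frac1{H\sqrt Q}\sum_{q\le2Q}\sup_{\alpha\in\mathbb R}\Big|\sum_{1\le h\le32H}\lambda_q(h)e(h\alpha)\Big|.
\]
If $q=bc^2$ with $b$ squarefree, then $\lambda_q(h)=\sum d\mu(l)(\frac lb)(\frac{h/(d^2l)}b)$, summed over $dl\mid c$ with $d^2l\mid h$. Bellotti and Kerr \cite[Lemma 3.1]{BK} deduce from the quadratic large sieve \cite{HB95} that, for $A,B\ge1$,
\[
\sum_{\substack{b\sim A\\ b\text{ odd, squarefree}}}\sup_\alpha\Big|\sum_{t\sim B}\Big(\frac tb\Big)e(t\alpha)\Big|\ll_\eps(AB)^\eps\big(AB^{3/4}+A^{3/4}B^{5/4}\big).
\]
We apply this with $A\ll Q/c^2$ and $B\ll H/d^2$. The sums over $c,d,l$ converge, and we get $\cS\lesssim H^{-1}Q^{-1/2}(QH^{3/4}+Q^{3/4}H^{5/4})$, as claimed.
\end{proof}

\begin{lemma}\label{lem:weyl}
Let $\frac12\le\beta<1$ and $\delta\geq0$. Suppose that $L(\beta+it,\chi)\ll_\eps(k(1+|t|))^{\delta+\eps}$ for all primitive quadratic characters $\chi$ of conductor $k$. Then $\cS\lesssim R^{1/8}+R^{2\delta}LQ^{\beta-1}$.
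\end{lemma}

\begin{proof}
If $n$ is not a square, Mellin inversion on the line $\mathrm{Re}\,s=\beta$ gives
\[
\sum_q\lambda_q(n)w\Big(\frac qQ\Big)=\sum_{\substack{d^2\mid n\\ d\text{ odd}}}d\sum_{m\ge1}\chi_{4n/d^2}(m)w\Big(\frac{d^2m}Q\Big)\ll_\eps Q^\beta|n|^{\delta+\eps}.
\]
For $Y\ge1$ the interval $[X-Y,X+Y]$ contains $O(1+Y|X|^{-1/2})$ squares. By Lemma~\ref{lem:lambda}(a) and \eqref{eq:range}, the squares $n$ therefore contribute $\lesssim1+L|X|^{-1/2}\ll R^{1/8}$.
\end{proof}

The pair $(\beta,\delta)=(\frac12,\frac16)$ is allowed by the Weyl bound of Conrey and Iwaniec \cite{CoI}, in the form of Petrow and Young \cite[Theorem 1.1]{PY}. The hypothesis of Theorem~\ref{thm:zf} allows $\delta=0$ with any $\beta>\frac78$ (see \cite[(7.2)]{JLSX}), and that of Theorem~\ref{thm:lin} allows $(\frac12,0)$.

\section{Exponential sums over Farey fractions}\label{sec:farey}

In this section $X>0$ and $H,L\ge1$, all parameters are at most $R^{O(1)}$, and
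\[
Q=HL,\qquad M=X/L^2.
\]
Let $\omega$ be a smooth complex function supported in a fixed compact subset of $(0,\infty)$. Implied constants may depend on bounds for finitely many derivatives of $\omega$. Put
\[
\Phi(z)=\omega\Big(\frac zL\Big)e\Big(-\frac Xz\Big),\qquad T(\theta)=\sum_{n\in\Z}\Phi(n+\theta),\qquad \cM=\frac1Q\sum_{h\le H}\sum_{\substack{a\bmod h\\(a,h)=1}}\Big|T\Big(\frac ah\Big)\Big|^2.
\]

\subsection{First estimates}

\begin{lemma}\label{lem:SM}
Let $X,L,H$ be as in Section~\ref{sec:char}. If $\cM\lesssim B$ for the parameters $(|X|/64,L,256H)$ and all $\omega$, then $|\cS|^2\lesssim B$.
\end{lemma}

\begin{proof}
In \eqref{eq:dual}, fix the sign of $h$ and write $(q/Q)^{-1/2}w(q/Q)$ as a Mellin integral of $(q/Q)^{-it}$. Put $z=q/(8|h|)$. Apart from the factor $\iota_q(\frac2q)e(h\nu q/8)\lambda_q(h)$, which has period $8|h|$ in $q$, and a factor of modulus one independent of $q$, the summand is
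\[
(z/L)^{-it}\,\hat W\Big(\frac{\pm L}{64z}\Big)e\Big(\frac{\mp X}{64z}\Big).
\]
Its sum over $q\equiv a\pmod{8|h|}$ is $T(a/(8|h|))$ or its conjugate, for a weight $\omega_t$ whose derivatives grow polynomially in $t$. By Lemma~\ref{lem:lambda}(a) only the pairs $(h,a)$ with $(a,8h)=d^2$ occur, with coefficients of size $d$. For fixed $d$ they give $O(H^2/d^4)$ distinct Farey fractions of order $256H$. By Cauchy's inequality the integrand is $\ll\sum_{d\le 16H^{1/2}}d^{-1}\cM^{1/2}$. Since $\cM$ is homogeneous in $\omega$, our bound for it grows polynomially in $t$, and the Mellin integral converges.
\end{proof}

\begin{lemma}\label{lem:classical}
\textup{(a)} We have $\cM\ll H(M+M^{-1})$.

\textup{(b)} If $M\ge1$, then $\cM\ll HM^{1/7}L^{4/7}$.

\textup{(c)} If $M\ge1$, then $\cM\ll H+M/H$.
\end{lemma}

\begin{proof}
The second derivative test gives $T\ll(ML)^{1/2}+(L/M)^{1/2}$, and the exponent pair $(\frac1{14},\frac{11}{14})$ gives $T\ll M^{1/14}L^{11/14}$ (see \cite{GK}). For (c), write $T(\theta)=\sum_k\hat\Phi(k)e(k\theta)$. Here $\hat\Phi(k)\ll(L/M)^{1/2}$, and the terms with $|k|$ larger than a suitable multiple of $M$ contribute $O(1)$, by partial integration. The classical large sieve gives $Q\cM\ll(H^2+M)L$.
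\end{proof}

\subsection{Enlarging the denominators}
We shall use van der Corput's inequality in the following form. If $(c_n)$ is supported on an interval of length $O(A)$ and $B\ll A$ is a positive integer, then
\begin{equation}\label{eq:vdc}
\Big|\sum_nc_n\Big|^2\ll\frac A{B^2}\sum_n\Big|\sum_{j=1}^Bc_{n+2j}\Big|^2=\frac AB\sum_{|r|<B}\Big(1-\frac{|r|}B\Big)\sum_nc_{n+r}\overline{c_{n-r}}.
\end{equation}
For small $\xi$, let $\Psi(\xi)$ be the value of $u+\frac12(u^2-\xi)^{-1}$ at its critical point near $u=1$. Then $\Psi$ is analytic near $0$, with $\Psi(0)=\frac32$ and $\Psi'(0)=\frac12$. Put
\begin{equation}\label{eq:g}
g(r,m)=(4Xrm^2)^{1/3}\,\Psi\Big(\Big(\frac{r^2m}{4X}\Big)^{2/3}\Big).
\end{equation}
For the rest of this section we assume that
\begin{equation}\label{eq:K}
M\ge1,\qquad1\le K\le LR^{-1/100}.
\end{equation}

\begin{lemma}\label{lem:reduction}
Let $P\ge1$. There are $K_1\in[1,K]$ and coefficients $|a_n|,|b_{r,p}|\le1$ such that
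\[
\cM\lesssim\frac{PQ}K+\frac{L\,|\Sigma|}{K(MK_1)^{1/2}},\qquad\Sigma=\sum_{n\asymp N}a_n\sum_{r\sim K_1}\sum_{p\sim P}b_{r,p}\,e\big(g(r,pn)\big),\qquad N=\frac{MK_1}{LP}.
\]
Here $p$ runs over all integers in $[P,2P)$.
\end{lemma}

\begin{proof}
We may take $K$ to be an integer. By \eqref{eq:vdc} we have $|T(\theta)|^2\ll(L/K)G(\theta)$, where
\[
G(\theta)=\sum_{|r|<K}\Big(1-\frac{|r|}K\Big)\sum_n\Phi(n+\theta+r)\overline{\Phi(n+\theta-r)}.
\]
The middle expression in \eqref{eq:vdc} shows that $G\ge0$. Hence, for all positive integers $h$ and $p$,
\begin{equation}\label{eq:positivity}
\sum_{a\bmod h}G\Big(\frac ah\Big)\le\sum_{a\bmod hp}G\Big(\frac a{hp}\Big)=hp\sum_{|r|<K}\Big(1-\frac{|r|}K\Big)\sum_{k\in\Z}I(r,hpk),
\end{equation}
by Poisson summation, where
\[
I(r,m)=\int\omega\Big(\frac{z+r}L\Big)\overline{\omega\Big(\frac{z-r}L\Big)}\,e\Big(\frac{2Xr}{z^2-r^2}+mz\Big)dz=\overline{I(-r,-m)}.
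\]

Let $r\ge0$. Unless $r>0$ and $m\asymp Mr/L$ with $m>0$, partial integration gives $I(r,m)\ll L(1+Mr+|m|L)^{-3}$. In the remaining case put $z_0=(4Xr/m)^{1/3}\asymp L$ and $z=z_0u$. The phase becomes $mz_0(u+\frac12(u^2-\xi)^{-1})$, with $\xi=(r/z_0)^2\ll R^{-1/50}$ and $mz_0\asymp Mr$. Its critical value is $g(r,m)$. For $r\sim K_1$, the method of stationary phase gives
\[
I(r,m)=\frac L{(MK_1)^{1/2}}\,U\Big(\frac r{K_1},\frac{mL}{MK_1}\Big)e\big(g(r,m)\big)+O\big(L(Mr)^{-3/2}\big),
\]
where $U$ has bounded derivatives and vanishes unless its second argument is $\asymp1$. The error terms and the non-stationary integrals, summed over all $r$ and $m$, amount to $O(L)$.

Now sum \eqref{eq:positivity} over $h\le H$ and average over $p\sim P$. The terms $O(L)$ contribute $\ll Q^{-1}(L/K)H^2PL=PQ/K$ to $\cM$. In the main terms put $n=hk$, so that $n\asymp N$. This variable carries the coefficient $\sum_{h\mid n,\,h\le H}h\lesssim H$, and the factor $p$ in \eqref{eq:positivity} is offset by the averaging over $p$. Split the range of $r$ dyadically, and separate the variables $r$, $p$, $n$ in $U$ by Mellin inversion. Since $Q^{-1}(L/K)HL=L/K$, the lemma follows.
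\end{proof}

\subsection{The second application of Cauchy's inequality}
Define
\begin{gather*}
E_0(F,N)=F^{1/2},\qquad E_1(F,N)=F^{13/84}N^{1/2},\\
E_2(F,N)=F^{3/10}N^{1/4}+F^{9/20}N^{1/20}+F^{12/25}.
\end{gather*}

\begin{lemma}\label{lem:single}
Let $N\gg1$, and on an interval $I$ of numbers $x\asymp N$ let
\begin{equation}\label{eq:twoterm}
f(x)=F_1\Big(\frac xN\Big)^{2/3}(1+u_1(x))+F_2\Big(\frac xN\Big)^{4/3}(1+u_2(x))
\end{equation}
be real, with $x^ju_i^{(j)}(x)\ll_jR^{-1/50}$ for $j\ge0$. Put $F=|F_1|+|F_2|>0$.

\textup{(a)} For each $\eps>0$ there is $\eta>0$ such that, if $|F_2|\le\eta|F_1|$ and $E\in\{E_0,E_1,E_2\}$, then
\[
\sum_{n\in I}e(f(n))\ll_\eps R^\eps\big(E(F,N)+NF^{-1/2}\big).
\]

\textup{(b)} In all cases $\sum_{n\in I}e(f(n))\ll F^{1/2}+NF^{-1/3}$.
\end{lemma}

\begin{proof}
Both parts are trivial for $F\le1$.

(a) The derivatives of $f$, up to any fixed order, are as close as we wish in ratio to those of $F_1(x/N)^{2/3}$. The case $E_0$ is the second derivative test, and it implies the other two if $F\le N$. Let $F>N$. The case $E_1$ is Bourgain's exponent pair $(\frac{13}{84}+\eps,\frac{55}{84}+\eps)$ \cite[Theorem 6]{Bou}.

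For $E_2$, van der Corput's $B$-process \cite[Lemmas 3.6, 3.9]{GK} bounds the sum by
\[
NF^{-1/2}\Big(1+\max_{I^*}\Big|\sum_{s\in I^*}e(f^*(s))\Big|\Big)+\log2F.
\]
Here the intervals $I^*$ have length $O(Y)$ with $Y=F/N$, and $f^*$ is close to a multiple of $s^{-2}$, so that $|f^{*(5)}|\asymp\lambda=FY^{-5}$. By Heath-Brown's derivative test \cite[Theorem 1]{HB17} of order five, the inner sum is
\[
\ll_\eps Y^{1+\eps}\big(\lambda^{1/20}+Y^{-1/20}+Y^{-1/10}\lambda^{-1/50}\big).
\]
This gives the three terms of $E_2$.

(b) If $|F_2|/|F_1|$ is small, the second derivative test suffices. Otherwise $|F_2|\asymp F$, and $v(x)=N^2(x/N)^{4/3}f''(x)$ satisfies $v\ll F$ and $|v'|\asymp F/N$. The set where $|v|\le F^{2/3}$ is an interval of length $O(NF^{-1/3})$, on which we estimate trivially. For dyadic $\rho$ with $F^{-1/3}\le\rho\ll1$, the set where $|v|\sim\rho F$ consists of at most two intervals of length $O(\rho N)$. On these the second derivative test gives $O(\rho^{3/2}F^{1/2}+N(\rho F)^{-1/2})$. Summing over $\rho$ proves (b).
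\end{proof}

\begin{proposition}\label{prop:main}
Assume \eqref{eq:K}, and let $E\in\{E_0,E_1,E_2\}$.

\textup{(a)} For $P\ge1$ and $Z=1+K^3/L^2$,
\[
\cM^2\lesssim\frac{P^2Q^2}{K^2}+\frac MP+LP\,E\Big(MK,\frac{MK}{LP}\Big)+(MK)^{1/2}+\frac{LPM^{1/2}Z^{3/2}}K+\frac{(M^2L^2P)^{1/3}Z}K.
\]

\textup{(b)} For $J\ge1$,
\[
\cM^2\lesssim\frac{Q^2}{K^2}+JM+L\,E\Big(\frac{MK}J,\frac{MK}L\Big)+K.
\]
\end{proposition}

\begin{proof}
(a) In Lemma~\ref{lem:reduction} we may assume $N\gg1$, since otherwise $\Sigma$ is empty. Cauchy's inequality in $n$ gives
\begin{equation}\label{eq:cauchy}
\cM^2\lesssim\frac{P^2Q^2}{K^2}+\frac L{K^2P}\sum_{r_1,r_2\sim K_1}\sum_{p_1,p_2\sim P}\Big|\sum_{n\asymp N}e(f(n))\Big|,
\end{equation}
where $f(x)=g(r_1,p_1x)-g(r_2,p_2x)$. Put $A_i=(4Xr_ip_i^2)^{1/3}$ and $B_i=(r_i^2p_i/4X)^{2/3}$. By \eqref{eq:g},
\[
f(x)=(A_1-A_2)x^{2/3}\Psi(B_1x^{2/3})+A_2(B_1-B_2)x^{4/3}\int_0^1\Psi'\big((B_2+t(B_1-B_2))x^{2/3}\big)\,dt.
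\]
We have $A_iN^{2/3}\asymp MK_1$ and $B_iN^{2/3}\asymp\kappa$, where $\kappa=(K_1/L)^2\le R^{-1/50}$. As $\Psi(0)\Psi'(0)\ne0$, the function $f$ has the form \eqref{eq:twoterm}, with
\[
|F_1|\asymp MK_1\alpha_1,\quad|F_2|\asymp MK_1\kappa\alpha_2,\qquad\alpha_1=\Big|\log\frac{r_1p_1^2}{r_2p_2^2}\Big|,\quad\alpha_2=\Big|\log\frac{r_1^2p_1}{r_2^2p_2}\Big|.
\]
For given $r_1,p_1,p_2$ there are $O(1+tK_1)$ values of $r_2$ with $\alpha_1\le t$. Let $C_0=C_0(\eps)$ be large. We distinguish three kinds of terms.

The diagonal terms $(r_1,p_1)=(r_2,p_2)$ contribute $\ll LK_1N/K^2\le M/P$ to \eqref{eq:cauchy}.

Next suppose that $p_1=p_2$ and $r_1\ne r_2$, so that $\alpha_2=2\alpha_1$, or that $\alpha_1\ge C_0(\kappa+1/K_1)$. Then $\alpha_1\gg1/K_1$, and Lemma~\ref{lem:single}(a) applies. Since $\sum_{r_2}\alpha_1^{-1/2}\ll K_1$, these terms contribute
\[
\lesssim LP\big(E(MK_1,N)+N(MK_1)^{-1/2}\big)\le LP\,E\Big(MK,\frac{MK}{LP}\Big)+(MK)^{1/2}.
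\]

There remain $O(K_1P^2Z)$ terms, with $p_1\ne p_2$ and $\alpha_1<C_0(\kappa+1/K_1)$. For these we have $2\alpha_1+\alpha_2\ge3|\log(p_1/p_2)|\gg1/P$, and so $MK_1\kappa/P\ll F\ll MZ$. By Lemma~\ref{lem:single}(b), each inner sum is
\[
\ll(MZ)^{1/2}+N(MK_1\kappa/P)^{-1/3}=(MZ)^{1/2}+M^{2/3}L^{-1/3}P^{-2/3}.
\]
Multiplying by $LPZ/K$ gives the last two terms in (a).

(b) Take $P=1$, and divide the range of $r$ into $\lceil J\rceil$ equal intervals before applying Cauchy's inequality. We obtain \eqref{eq:cauchy} with the multiple sum multiplied by $J$ and restricted to $|r_1-r_2|\le K_1/J$. The diagonal contributes $O(JM)$. Off the diagonal, Lemma~\ref{lem:single}(a) applies with $F\asymp M|r_1-r_2|$, and gives $\lesssim L\,E(MK/J,MK/L)+(JMK)^{1/2}$. Finally $(JMK)^{1/2}\le JM+K$.
\end{proof}

\subsection{An estimate from the double large sieve}
The next bound is needed only for Theorem~\ref{thm:lin}. Its proof follows the method of Fouvry and Iwaniec \cite{FI}, and uses two of their statements. The first is the double large sieve of Bombieri and Iwaniec \cite[Proposition 1]{FI}: if $|x_i|\le A$, $|y_j|\le B$ and $|a_i|,|b_j|\le1$, then
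\begin{equation}\label{eq:dls}
\Big|\sum_{i,j}a_ib_je(x_iy_j)\Big|^2\ll(1+AB)\,\#\{|x_i-x_{i'}|\le B^{-1}\}\,\#\{|y_j-y_{j'}|\le A^{-1}\}.
\end{equation}
The second \cite[Proposition 2]{FI} concerns $t_a(m,d)=(m+d)^a-(m-d)^a$, with $0<a<1$ fixed. If $3B\le A$, $1\le B\le A^{1/2}$ and $\rho>0$, then
\begin{equation}\label{eq:spacing}
\#\{m,m'\sim A,\ d,d'\sim B:|t_a(m,d)-t_a(m',d')|\le\rho A^{a-1}B\}\ll(AB+\rho A^2B^2)\log^42A.
\end{equation}

\begin{proposition}\label{prop:dls}
Assume \eqref{eq:K}. Then $\cM^2\lesssim Q^2/K^2+MK/\Delta(K)$, where
\[
\Delta(K)=\min\big\{(MK^3/L^2)^{1/4},\ K^{1/3},\ (MK/L)^{1/4},\ (L/K)^{1/3}\big\}.
\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:reduction} with $P=1$. Since $K_1^3/\Delta(K_1)$ increases with $K_1$, it suffices to show that $|\Sigma|^2\lesssim(K_1N)^2/\Delta(K_1)$. We may assume that $\Delta=\lfloor\Delta(K_1)\rfloor$ is large. Apply Cauchy's inequality in $n$, and \eqref{eq:vdc} in $r$ with $B=\Delta$. Then apply Cauchy's inequality in $r$ and the shift, and \eqref{eq:vdc} in $n$ with $B=\Delta^2$. This gives
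\[
\Big(\frac{|\Sigma|}{K_1N}\Big)^4\ll\frac1{\Delta^2}+\frac{|\mathcal B|}{K_1N\Delta^3},\qquad\mathcal B=\sum_{1\le d<\Delta}\sum_r\sum_{1\le l<\Delta^2}\sum_n\Big(1-\frac l{\Delta^2}\Big)e(\varphi),
\]
where $r\pm d$ and $n\pm l$ lie in the original ranges. If $\Psi(\xi)=\sum_j\Psi_j\xi^j$, then
\[
\varphi=\sum_{j\ge0}\Psi_j(4X)^{(1-2j)/3}\,t_{(1+4j)/3}(r,d)\,t_{(2+2j)/3}(n,l).
\]
The term of index $j$ is $\ll(L/K_1)\,dl\,(C_1K_1/L)^{2j}$ for some constant $C_1$. The maxima of the terms with $j\ge1$ thus have sum $O(\Delta^3K_1/L)=O(1)$. Each of them is a function of $(r,d)$ times a function of $(n,l)$. Expanding their exponential in a power series, we may therefore absorb them into bounded coefficients depending on $(r,d)$ and on $(n,l)$ separately.

Split $d,l,n$ into dyadic ranges, with $d\sim B_1$ and $l\sim B_2$. The term $j=0$ has size $F=LB_1B_2/K_1\ge1$. By \eqref{eq:dls} and \eqref{eq:spacing}, which applies because $\Delta^3\le K_1$ and $\Delta^4\le N$, the square of each piece of $\mathcal B$ is
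\[
\lesssim F\Big(K_1B_1+\frac{K_1^2B_1^2}F\Big)\Big(NB_2+\frac{N^2B_2^2}F\Big).
\]
This increases with $B_1$ and $B_2$. Hence
\[
\Big(\frac{|\mathcal B|}{K_1N\Delta^3}\Big)^2\lesssim\frac{L^2}{MK_1^3}+\frac1{K_1\Delta}+\frac1{N\Delta^2}+\frac{K_1}{L\Delta^3}\ll\frac1{\Delta^4}.\qedhere
\]
\end{proof}

\section{Boundary terms: short sums of \texorpdfstring{$\cL_D(1)$}{L-values}}\label{sec:boundary}

Let $\mathcal D$ be the set of non-square discriminants of a given sign, or the subset of those divisible by $4$.

\begin{proposition}\label{prop:boundary}
Let $\sigma\ge\frac18$ be admissible. There is a constant $c_{\mathcal D}$ such that, for $0\le Y\le R$,
\[
\sum_{\substack{D\in\mathcal D\\ R^2<|D|\le R^2+Y}}\cL_D(1)=c_{\mathcal D}Y+O_\eps(R^{\sigma+\eps}).
\]
\end{proposition}

\begin{proof}
Insert Lemma~\ref{lem:afe}. Since $\sqrt{|D|}=R+O(1)$, replacing $V(m/\sqrt{|D|})$ by $V(m/R)$ changes each term by $\lesssim R^{-1}$. The interval contains at most one square $D$, and including the corresponding series costs $\lesssim1$. By \eqref{eq:cD}, up to an error $\lesssim1$ our sum is
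\begin{equation}\label{eq:expand}
\sum_{i,j\ge0}2^{-i-j}\sum_{\nu\in\mathcal A_i}\chi_\nu(2)^j\sum_q\frac1qV\Big(\frac{4^i2^jq}R\Big)\sum_{\substack{n\in I_i\\ n\equiv\nu\ (8)}}\lambda_q(n).
\end{equation}
Here $I_i=\pm4^{-i}(R^2,R^2+Y]$ and $\mathcal A_i=\{0,1,4,5\}$, except that $\mathcal A_0=\{0,4\}$ if $4\mid D$ is required. Also $\chi_\nu(2)$ is the common value of $\chi_n(2)$ for $n\equiv\nu\pmod8$.

Write the innermost sum as $\frac18|I_i|\one_{q=\sq}+\mathcal E(q)$. By \eqref{eq:Vsq}, the first part contributes $c_{\mathcal D}Y+O(YR^{-9/10})$ to \eqref{eq:expand}. In the second part we may restrict to $4^i2^jq\le R^{1+\eps}$, by the decay of $V$.

Choose a Schwartz function $\phi$ such that $\hat\phi=1$ on $[-1,1]$ and $\hat\phi=0$ outside $[-2,2]$. Put $\Theta(x)=\int_{-\infty}^x\phi$ and $W(x)=\Theta(x)-\Theta(x/2)$; then $W$ is as in Section~\ref{sec:char}. Let $X_1\le X_2$ be the endpoints of $I_i$, and put
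\[
\psi_L(x)=\Theta\Big(\frac{x-X_1}L\Big)-\Theta\Big(\frac{x-X_2}L\Big).
\]
We have $\one_{I_i}(x)-\psi_1(x)\ll\sum_k(1+|x-X_k|)^{-2}$. For $L>16q$, Poisson summation and Lemma~\ref{lem:lambda}(c) give $\sum_{n\equiv\nu\,(8)}\lambda_q(n)\psi_L(n)=\frac18|I_i|\one_{q=\sq}$. Telescoping, we get
\[
\mathcal E(q)=\sum_{L=1,2,4,\dots}\ \sum_{n\equiv\nu\ (8)}\lambda_q(n)\Big(W\Big(\frac{n-X_1}L\Big)-W\Big(\frac{n-X_2}L\Big)\Big)+O\Big(\sum_{k=1}^2\sum_n\frac{|\lambda_q(n)|}{(1+|n-X_k|)^2}\Big).
\]
By Lemma~\ref{lem:lambda}(a) the error term contributes $\lesssim1$ to \eqref{eq:expand}. A smooth dyadic partition in $q$ turns the rest, for each $i,j,\nu$, into $O(\log^2R)$ sums $\cS$ with $Q\le2R^{1+\eps}4^{-i}$ and $|X|\asymp R^24^{-i}$. These satisfy \eqref{eq:range} with $2R^{1+\eps}$ in place of $R$, and the proposition follows.
\end{proof}

\section{Transfer principle and proofs of the theorems}\label{sec:proofs}

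\subsection{Transfer to the sharp sums}

\begin{proposition}\label{prop:transfer}
Let $\sigma\in[\frac18,1)$ be admissible, and put $\vartheta=(1+\sigma)/2$. Then the four formulas of Theorems~\ref{thm:neg} and~\ref{thm:pos} hold with error terms $O_\eps(N^{\vartheta+\eps})$, and that of Corollary~\ref{cor:sphere} holds with error term $O_\eps(R^{2\vartheta+\eps})$.
\end{proposition}

\begin{proof}
Let $a(n)$ be $\Np(n)$, $\Np(n)\one_{4\mid n}$, $\Nm(n)$ or $\Nm(n)\one_{4\mid n}$, and let $c_a$ be $\frac{\pi^2}6$, $\frac{\pi^2}{12}$, $\frac\pi6$ or $\frac\pi{12}$ accordingly. Let $f(t)=\rho_0(4(t-R))$, where $\rho_0$ is smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

We use the transfer principle \cite[Proposition 7.1, Corollary 7.2]{JLSX}, a consequence of Shintani's functional equation, with smoothing width $\frac14$. It states that the four formulas hold with exponent $\vartheta$ under two conditions. The first is that
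\begin{equation}\label{eq:bdry}
\sum_{n>R^2}a(n)f(\sqrt n)=c_a\int_R^\infty t^2f(t)\,dt+O_\eps(R^{2\vartheta+\eps})
\end{equation}
in all four cases. The second is that the dual sums of \cite[Lemma 6.1]{JLSX} are $O_\eps(R^{2\vartheta+\eps})$. For width $\frac14$ the second condition is trivial: by \cite[Lemma 2.7]{JLSX}, the $n$-th term of each dual sum is $O(Rn^{-2+\eps})$.

By \eqref{eq:cnf}, Proposition~\ref{prop:boundary} and partial summation, \eqref{eq:bdry} holds with some constant $c$ in place of $c_a$. Applying Proposition~\ref{prop:boundary} to consecutive intervals gives $\sum_{n\le x}a(n)=(\frac c3+o(1))x^{3/2}$. Comparison with the known leading term $\frac{c_a}3x^{3/2}$ shows that $c=c_a$. This proves the first assertion.

Under the same conditions, \cite[Proposition 7.1]{JLSX} gives
\[
\sum_{n\le x}\Nm(n)=\frac\pi{18}x^{3/2}-\frac x4+O_\eps(x^{\vartheta+\eps}),\qquad\sum_{n\le x}\Nm(4n)=\frac{2\pi}9x^{3/2}-\frac x2+O_\eps(x^{\vartheta+\eps}).
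\]
The second assertion follows, since $n$ has $12(\Nm(4n)-2\Nm(n))$ representations as a sum of three squares.
\end{proof}

It remains to show that $\sigma=\frac3{10}$, $\frac{241}{825}$ and $\frac{23}{96}$ are admissible under the respective hypotheses. Consider a sum $\cS$, and put $H=Q/L$ and $M=|X|/(64L^2)$. By \eqref{eq:range} we have $M\gg H^2R^{-1/4}$. If $M<1$, then $H\ll R^{1/8}$, and Lemmas~\ref{lem:SM} and~\ref{lem:classical}(a) give $\cS\lesssim R^{1/8}$. So let $M\ge1$, and write
\[
L\asymp R^x,\qquad Q=R^y,\qquad0\le x\le y\le1.
\]
By Lemma~\ref{lem:BK} we may assume $y>2\sigma$. By Lemma~\ref{lem:SM} it suffices to prove $\cM^2\lesssim R^{4\sigma}$. All our remaining bounds for $\cM$ increase with $M$, so in evaluating them we replace $M$ by $R^{2-2x}$.

\subsection{Unconditional estimates}\label{ssec:uncond}
The following discussion applies to any $\sigma\in[\frac7{24},\frac3{10}]$. By Lemma~\ref{lem:weyl} and the Weyl bound we may assume that
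\begin{equation}\label{eq:PYfail}
y<2x+\tfrac23-2\sigma.
\end{equation}

Suppose first that $x\ge1-2\sigma$. We apply Proposition~\ref{prop:main}(b) with $E_0$ and
\begin{equation}\label{eq:KJ}
K=R^{y-2\sigma},\qquad J=R^{4\sigma-2+2x}.
\end{equation}
From $y\le1$ and \eqref{eq:PYfail} we get $y-x<\frac{13}{24}$, so \eqref{eq:K} holds. The terms $Q^2/K^2$, $JM$ and $K$ are $O(R^{4\sigma})$. The remaining term has exponent $2-x+\frac y2-3\sigma<\frac73-4\sigma\le4\sigma$, as required.

Now suppose that $x<1-2\sigma$. We apply Proposition~\ref{prop:main}(a) with $E_2$ and
\[
P=R^{2-2x-4\sigma},\qquad K=R^k,\qquad k=2-2x+y-6\sigma>0.
\]
The first two terms are $O(R^{4\sigma})$. The exponents of $LP$, $MK$ and $Z$ are
\[
s=2-x-4\sigma,\qquad t=4-4x+y-6\sigma,\qquad z=\max\{0,3k-2x\}.
\]
The three terms coming from $E_2$ and the last two terms have the exponents
\begin{gather*}
e_1=\tfrac34s+\tfrac{11}{20}t,\qquad e_2=\tfrac{19}{20}s+\tfrac12t,\qquad e_3=s+\tfrac{12}{25}t,\\
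e_4=1-y+2\sigma+\tfrac32z,\qquad e_5=2-\tfrac43(x+\sigma)-k+z,
\end{gather*}
and $(MK)^{1/2}\le R^{e_2}$. So it suffices to have
\begin{equation}\label{eq:check}
x-k>\tfrac1{100},\qquad\max\{e_1,\dots,e_5\}\le4\sigma.
\end{equation}
These conditions define a convex set of points $(x,y)$. On a polygon they need only be checked at the vertices, which is done in Table~\ref{tab:vertices}.

\begin{table}[ht]
\centering
\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}llcccccc@{}}
\toprule
 & $(x,y)$ & $x-k$ & $e_1$ & $e_2$ & $e_3$ & $e_4$ & $e_5$\\
\midrule
$\sigma=\frac3{10}$ & $(\frac{16}{45},\frac79)$ & 0.08 & 1.189 & $4\sigma$ & 1.192 & 0.956 & 0.949\\
$4\sigma=1.2$ & $(\frac25,\frac45)$ & 0.20 & 1.070 & 1.080 & 1.072 & 0.800 & 0.867\\
 & $(\frac25,\frac{13}{15})$ & 0.13 & 1.107 & 1.114 & 1.104 & 0.734 & 0.800\\
\midrule
$\sigma=\frac{241}{825}$ & $(\sigma+\frac19,\frac89)$ & 0.07 & 1.159 & $4\sigma$ & 1.160 & 0.970 & 0.926\\
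$4\sigma=1.1684\ldots$ & $(\frac54\sigma,2\sigma)$ & 0.26 & 1.104 & 1.129 & 1.125 & 1.000 & 1.023\\
 & $(1-2\sigma,2\sigma)$ & 0.41 & 0.955 & 0.980 & 0.977 & 1.000 & 1.057\\
 & $(1-2\sigma,\frac83-6\sigma)$ & 0.08 & 1.136 & 1.145 & 1.135 & 0.907 & 0.885\\
\bottomrule
\end{tabular}
\vspace{6pt}
\caption{Verification of \eqref{eq:check}. The values of $x-k$ are rounded down and those of $e_i$ are rounded up. The two entries $4\sigma$ are exact.}\label{tab:vertices}
\end{table}

\begin{proof}[Proof of Theorems~\ref{thm:neg} and~\ref{thm:pos}]
Let $\sigma=\frac3{10}$ and $x<\frac25$. If $2y-x\le\frac65$, then also $x+y\le\frac65$, and Lemma~\ref{lem:BK} gives $\cS\lesssim R^{3/10}$. Otherwise, by \eqref{eq:PYfail}, the point $(x,y)$ lies in the triangle
\[
x\le\tfrac25,\qquad\tfrac35+\tfrac x2\le y\le2x+\tfrac1{15}.
\]
Its vertices are the first three points of Table~\ref{tab:vertices}. Hence $\frac3{10}$ is admissible, and Proposition~\ref{prop:transfer} applies with $\vartheta=\frac{13}{20}$.
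\end{proof}

\subsection{The zero-free hypothesis}

\begin{proof}[Proof of Theorem~\ref{thm:zf}]
Let $\sigma=\frac{241}{825}$, which exceeds $\frac7{24}$. Lemma~\ref{lem:weyl} now gives $\cS\lesssim R^{1/8}+R^{x-y/8}$ as well. By Section~\ref{ssec:uncond}, only the quadrilateral
\[
x\le1-2\sigma,\qquad2\sigma\le y\le\min\big\{8(x-\sigma),\ 2x+\tfrac23-2\sigma\big\}
\]
remains. Its vertices are the last four points of Table~\ref{tab:vertices}. Hence $\sigma$ is admissible, and Proposition~\ref{prop:transfer} applies with $\vartheta=\frac{533}{825}$.
\end{proof}

\subsection{The Lindel\"of hypothesis}

\begin{proof}[Proof of Theorem~\ref{thm:lin}]
Let $\sigma=\frac{23}{96}$. Put $u=2x-y$ and $v=y-x\geq0$, so that $x=u+v$, $y=u+2v$ and $H\asymp R^v$. Lemma~\ref{lem:weyl} gives $\cS\lesssim R^{1/8}+R^{u/2}$. We may therefore assume $u>2\sigma$, and then $v<\frac12-\sigma<2\sigma$. There are four cases.

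If $v\ge\frac3{16}$, then $M/H$ has exponent $2-2u-3v\le2\sigma$, and Lemma~\ref{lem:classical}(c) suffices.

If $x\le1-2\sigma=\frac{25}{48}$, then $v<\frac1{24}$. Lemma~\ref{lem:classical}(b) bounds $\cM$ with the exponent $v+\frac27(1+x)\le\frac{10}{21}<2\sigma$.

From now on $x>1-2\sigma$ and $v<\frac3{16}$. Choose $K$ and $J$ as in \eqref{eq:KJ}. Then $L/K$ has exponent $2\sigma-v>\frac14$, so \eqref{eq:K} holds. If $v\le\frac18$, we apply Proposition~\ref{prop:main}(b) with $E_1$. As before only the term with $E_1$ needs attention. Its exponent is
\[
1-\sigma+\tfrac v2+\tfrac{13}{84}(4-3u-2v-6\sigma)\le1-\sigma+\tfrac4{21}v+\tfrac{13}{21}(1-3\sigma)\le\tfrac{23}{24}=4\sigma.
\]

Finally let $\frac18<v<\frac3{16}$. We have $MK=R^{4\sigma+d}$, where $d=2-u-6\sigma<\frac1{12}$. The quantities $MK^3/L^2$, $K$, $MK/L$ and $L/K$ have the exponents
\[
d+2v>4d,\qquad u+2v-2\sigma>3d,\qquad2d+\tfrac{19}{48}-v>4d,\qquad2\sigma-v>3d.
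\]
Thus $\Delta(K)\gg R^d$, and Proposition~\ref{prop:dls} gives $\cM^2\lesssim R^{4\sigma}$.

Hence $\frac{23}{96}$ is admissible, and Proposition~\ref{prop:transfer} applies with $\vartheta=\frac{119}{192}$.
\end{proof}

In each of the three cases, Proposition~\ref{prop:transfer} also gives the corresponding assertion of Corollary~\ref{cor:sphere}.

\end{document}
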